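\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{teor}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{com}{Comment}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\sech}{\operatorname{sech}}

\begin{document}

\title{Asymptotic solitons in a shock problem for non-integrable equations of Korteweg--de Vries type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the equation $u_t+(u_{xx}+f(u))_x=0$ with an initial function that decays on the right and has a positive mean value on the left. For the KdV and mKdV equations, Khruslov and Kotlyarov showed by inverse scattering that the leading edge of a step splits into infinitely many asymptotic solitons.

We show that this phenomenon does not depend on integrability. Let $f''$ be uniformly close to a positive constant. Then for initial data of any size there are only two possibilities. Either the leading edge splits into an infinite train of solitary waves, none slower than the Rankine--Hugoniot speed, or it is headed by a solitary wave whose speed tends to infinity. Every bounded solution is of the first kind. The same splitting follows for shocks of small amplitude and an arbitrary nonlinearity with $f''(0)\ne0$. The main mechanism is that a solitary wave at the front can be displaced only by a faster one, whatever lies behind it.
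\end{abstract}

\section{Introduction}

The shock problem for the generalized Korteweg--de Vries equation
\begin{equation}\label{gkdv}
u_t+\bigl(u_{xx}+f(u)\bigr)_x=0
\end{equation}
is the Cauchy problem with an initial function $u_0$ that tends to $0$ as $x\to+\infty$ and to a constant $\ell>0$ as $x\to-\infty$. For the KdV equation, $f=3u^2$, Gurevich and Pitaevskii \cite{GP} predicted by the Whitham method that the step turns into an expanding zone of oscillations. The first rigorous result is due to Khruslov \cite{Kh}, who found that the front of this zone consists of infinitely many slowly separating solitons. For the modified equation the result reads as follows.

\begin{teor}[\cite{KK}]\label{thKK}
Let $f=2u^3$. Suppose that $u_0$ approaches its limits fast enough and has generic scattering data without discrete spectrum. Then there are constants $\alpha_n$ such that for every $N$, in the domain $x\ge4\ell^2t-(N+\frac14)\ell^{-1}\ln t$,
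\[
u(x,t)=\sum_{n=1}^N\frac{2\ell}{\cosh\bigl(2\ell(x-4\ell^2t)+(2n-\frac12)\ln t-\alpha_n\bigr)}+o(1),\qquad t\to\infty .
\]
\end{teor}

Kotlyarov and Minakov obtained the modulated elliptic wave behind the front \cite{KM10} and matched it with these solitons \cite{KM15}. Bertola and Minakov \cite{BM} described the transition zone. More general data are treated in \cite{KS,EGKT,EMT,GM}. All these works use the Lax pair.

Modulation theory predicts solitary waves at the leading edge for non-integrable equations as well \cite{El,EH,BS}. The rigorous long-time theory of such equations, however, concerns solutions of finite mass, mostly near one or several given solitary waves \cite{PW,MM01,MMT,MM08,Ng,Fr}. As far as we know, the emergence of solitary waves from a step has not been proved for any non-integrable equation (\ref{gkdv}). There are three obstacles. The solution has infinite mass. No bound on its amplitude is known for large times. Finally, the solitary waves may all have the same speed.

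We assume that
\begin{equation}\label{fcond}
f\in C^2(\R),\qquad f(0)=f'(0)=0,\qquad |f''-6|\le\eps\ \text{ on }\R .
\end{equation}
By a \emph{solution} we mean a distributional solution on $t\ge0$ which, for all $a$ and $T$, is bounded on $\R\times[0,T]$ and belongs to $C([0,T];H^1(a,\infty))$. For instance, let $f$ be entire, such as $3u^2+\eps(u-\sin u)$. Then such a solution exists and is unique whenever $u_0\in L^\infty(\R)\cap L^2(0,\infty)$ and $u_0'\in L^2(\R)$, in the sense of \cite{Pal}. In place of a limit at $-\infty$ we only require
\begin{equation}\label{mean}
\ell:=\liminf_{R\to\infty}\frac1R\int_{-R}^0u_0(x)\,dx>0 .
\end{equation}
For $c>0$ let $Q_c$ be the positive even decaying solution of $Q_c''+f(Q_c)=cQ_c$, so that $Q_c(x-ct)$ solves (\ref{gkdv}). Our main result is the following.

\begin{teor}\label{main}
There is an absolute constant $\eps_0>0$ with the following property. Let $f$ satisfy (\ref{fcond}) with $\eps=\eps_0$, and let $u$ be a solution satisfying (\ref{mean}). Then exactly one of two cases occurs.

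\noindent\textbf{A)} There are speeds $V_1\ge V_2\ge\dots\ge f(\ell)/\ell$ and functions $x_n(t)$, with $\dot x_n\to V_n$ and $x_n-x_{n+1}\to+\infty$, such that for all $N$ and $R$
\begin{equation}\label{train}
\Bigl\|u(\cdot,t)-\sum_{n=1}^NQ_{V_n}(\cdot-x_n(t))\Bigr\|_{L^2(x_N(t)-R,\,\infty)}\to0,\qquad t\to\infty .
\end{equation}
Moreover,
\begin{equation}\label{gaps}
\int^\infty e^{-a(x_n(t)-x_{n+1}(t))}\,dt<\infty\qquad\text{for every }a>\sqrt{V_n}.
\end{equation}

\noindent\textbf{B)} There are functions $c(t)$, $\xi(t)$ such that, as $t\to\infty$ outside a set of finite measure, $c(t)\to\infty$, $\xi(t)/t\to\infty$, and $\eta=u-Q_{c}(\cdot-\xi)$ satisfies
\[
c^{-3/2}\int_{|x-\xi|<R/\sqrt c}\eta^2\,dx\to0\ \text{ for every }R,\qquad c^{-3/2}\int_\xi^\infty\eta^2\,dx\le\frac1{100}.
\]

If $u$ is bounded above in the quadrant $x,t\ge0$, then case \textbf{A} occurs.
\end{teor}

\begin{com}
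The constant $\eps_0$ does not depend on the data, and no uniform bound on $u$ is assumed. So the front is never a monotone transition between the two states. In both cases it consists of solitary waves, of height at least $(\frac32-O(\eps_0))\ell$.
\end{com}

\begin{com}
By (\ref{gaps}), $x_n-x_{n+1}\ge(V_n^{-1/2}-o(1))\ln t$ outside a set of times of density zero. This is the order of the spacing in Theorem \ref{thKK}, where it equals $2V_n^{-1/2}\ln t+O(1)$.
\end{com}

\begin{com}
We do not know whether case \textbf{B} can occur. It is not easily dismissed, because in a non-integrable collision the taller wave can gain speed \cite{MM11a}. We also do not determine the speeds $V_n$, and we do not describe the interior of the oscillatory zone.
\end{com}

For weak shocks the global condition (\ref{fcond}) is not needed.

\begin{teor}\label{weak}
Let $f\in C^2$, $f(0)=f'(0)=0$ and $f''(0)>0$. There is $\delta_f>0$ such that case \textbf{A} holds for every solution satisfying (\ref{mean}) and $\sup_{x,t}|u|\le\delta_f$.
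\end{teor}

After a Galilean transformation and a change of sign, this covers any nonlinearity near any background $b$ with $f''(b)\ne0$.

The proof compares the solution with a solution of KdV on bounded time intervals only. This produces a solitary wave at the front. The convexity of $f$ then shows that the field behind the wave can only accelerate it. So the wave either survives forever or is replaced by one that is faster by a fixed factor. A surviving wave is subtracted, and the argument starts again.

Several tools are borrowed. We use Kato's weighted identity \cite{Kato}, the monotonicity and compactness method of Martel and Merle \cite{MM01}, and the linear theory of Pego and Weinstein \cite{PW}. A functional like (\ref{H}) appears in \cite{MT}, and the repulsion of two nearly equal waves was studied in \cite{Miz,MM11b}. Lemma \ref{behind} uses the test function method \cite{MP}, and the choice of scale in Section \ref{sform} resembles the point selection of \cite{PQS}. Monotonicity through the Miura map goes back to \cite{MV,BK}. A rigidity theorem for KdV solutions of finite mass is in \cite{Fr}.

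Section \ref{sprel} fixes the notation and states three estimates of the mass. Section \ref{sproof} derives Theorems \ref{main} and \ref{weak} from three lemmas, which are proved in Sections \ref{sform} and \ref{srep}. Appendix 1 contains the weighted estimates. Appendix 2 contains two facts on KdV solutions that do not decay on the left.

\section{Preliminaries}\label{sprel}

Throughout, $\eps\le1$ is small and $F(u)=\int_0^uf$. Unless stated otherwise, the constants $C$ depend only on their subscripts. The mass ahead of a point $X$ is
\[
m(v,X)=\int_X^\infty v^2\,dx .
\]

$\bullet$ \textbf{Scaling.} To \emph{pass to the scale $s$} means to replace $v$ by $s^{-1}v(s^{-1/2}x,s^{-3/2}t)$ and $f$ by $s^{-2}f(s\,\cdot)$. This preserves (\ref{fcond}). It divides speeds by $s$ and masses by $s^{3/2}$.

$\bullet$ \textbf{Solitary waves.} The relation $Q_c'^2=cQ_c^2-2F(Q_c)$ gives, for $\frac12\le c\le2$,
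\begin{equation}\label{Qprop}
\begin{gathered}
C^{-1}\le e^{\sqrt c|y|}Q_c\le C,\qquad |Q_c'|\le\sqrt c\,Q_c,\qquad |\partial_cQ_c|\le C(1+|y|)Q_c,\\
Q_c'\ge C^{-1}Q_c\quad\text{for }y\le-1 .
\end{gathered}
\end{equation}
As $\eps\to0$, the function $Q_c$ and its first derivatives in $y$ and $c$ converge uniformly to those of the KdV soliton $Q_c^0=\frac c2\sech^2(\sqrt c\,y/2)$. We write $Q^0=Q^0_1$.

Let $\mathcal A=\partial_y(-\partial_y^2+1-6Q^0)$ and $L^2_a=e^{-ay}L^2$. We use the following theorem of Pego and Weinstein \cite[Theorems 3.1, 4.2]{PW}; see also \cite[Section 2]{MT}. For $0<a<1/\sqrt3$ the generalized kernel of $\mathcal A$ in $L^2_a$ is spanned by $\partial_yQ^0$ and $\partial_cQ^0$, and the complementary spectral projection $\Pi$ satisfies
\begin{equation}\label{PW}
\|e^{t\mathcal A}\Pi\|_{L^2_a\to L^2_a}\le C_ae^{-t/C_a},\qquad t\ge0 .
\end{equation}

$\bullet$ \textbf{Approximate solutions.} Subtracting solitary waves from $u$ leads to a forced equation
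\begin{equation}\label{forced}
v_t+(v_{xx}+f(v))_x=G=G_0+\partial_xG_1 .
\end{equation}
Here $v$ has the regularity of a solution, $G_0,G_1\in C_tL^2(\R)$, and $G\in C_tL^2(a,\infty)$ for all $a$. We call $v$ an \emph{$\eps$-solution} on $[t_0,\infty)$ if (\ref{fcond}) and the following three conditions hold.
\begin{enumerate}
\item[(a)] The function $g(t)=\|G_0\|_{L^2}+\|G_1\|_{L^2}$ tends to $0$, and $g\le\eps$, $\int g^2dt\le\eps$.
\item[(b)] For weights $\psi$ supported in a right half-line, $|\int\psi vG\,dx|\le h(t)\|\psi\|_{W^{1,\infty}}$, where $h\le\eps$ and $\int h\,dt\le\eps$.
\item[(c)] Suppose that $s\ge1$ and that $c(t),\xi(t)$ satisfy, on an interval $I$,
\begin{equation}\label{track}
|c-s|\le\frac s{10},\qquad|\dot\xi-s|\le\frac s{10},\qquad\int_{|x-\xi|<s^{-1/2}}v^2\,dx\ge\frac{s^{3/2}}{10}.
\end{equation}
Then $\int_I\int Q_c(x-\xi)(|G_0|+|G_1|)\,dx\,dt\le\eps$.
\end{enumerate}
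An $\eps$-solution remains one in every scale $s\ge1$.

Let $S\ge0$, $|S_x|\le\Lambda S$, and $P(S,v)=f(S+v)-f(S)-f(v)$. Then
\begin{equation}\label{pair}
|P|\le7S|v|,\qquad\Bigl|\int\psi v\,\partial_xP\Bigr|\le C\int(|\psi_x|+\Lambda|\psi|)Sv^2 .
\end{equation}
Indeed, put $\mathcal P=\int_0^vP(S,r)\,dr$. Then $v_xP=\partial_x\mathcal P-S_x\partial_S\mathcal P$ with $|\mathcal P|\le4Sv^2$ and $|\partial_S\mathcal P|\le4v^2$, and we integrate by parts.

$\bullet$ \textbf{Weights.} Let $\chi$ increase from $0$ to $1$ on $[0,1]$, with $\chi'=Ce^{-1/(x(1-x))}$ there, and be constant on each side. Let $\phi(x)=\frac2\pi\arctan e^{x/3}$. Then
\[
\chi'\le C\chi^{2/3},\qquad\chi''^2+\chi'''^2\le C\chi',\qquad|\phi''|\le\phi'/3,\qquad|\phi'''|\le\phi'/9 .
\]
We fix an absolute constant $\theta\le1/20$, small enough for Lemma \ref{kato} and for Section \ref{slax}. The next three lemmas are proved in Appendix 1.

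\begin{lem}\label{kato}
Let $v$ solve (\ref{forced}), let $\dot X(t)\ge0$, and put $A=\int_X^{X+1}v^2$.

\noindent(i) For $\psi=\chi(x-X)$ and $J=\int\psi v^2$,
\[
\dot J+2\int\psi_xv_x^2\le C(1+J^{2/3})A+2\int\psi vG .
\]
(ii) Suppose that at time $t$ we have $Z\ge X$, $\dot X,\dot Z\ge s/2$ and $m(v,X)\le\theta s^{3/2}$ for some $s\ge\frac12$. Then for $\psi=\chi(x-X)\phi(x-Z)$,
\[
\frac d{dt}\int\psi v^2+\frac1{10}\int\psi_xv^2\le Ce^{-(Z-X)/3}A+2\int\psi vG .
\]
\end{lem}

\begin{lem}[ahead of the front]\label{ahead}
Let $v$ be an $\eps$-solution. Suppose that $\frac12\le\dot X\le\Lambda$ and $m(v(t),X(t))\le\theta\dot X(t)^{3/2}$ on $[t_1,t_2]$. Then for $K\ge1$
\[
m(v(t_2),X(t_2)+K)\le m\Bigl(v(t_1),X(t_1)+\frac{t_2-t_1}4\Bigr)+C_\Lambda e^{-K/6}+C\int_{t_1}^{t_2}h .
\]
\end{lem}

\begin{lem}[behind the front]\label{behind}
Let $v$ be an $\eps$-solution with $m(v(t),0)\le M$ for $|t|\le1$. Then for $R\ge1$ and $|t|\le\frac12$ each of the quantities
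\[
m(v(t),-R),\qquad\int_{-1/2}^{1/2}\int_{-R}^Rv_x^2\,dx\,dt,\qquad\frac d{dt}\int\chi(x+R)v^2\,dx
\]
is at most $C_MR^{15}$.
\end{lem}

The last lemma takes the place of the missing a priori bound. It assumes nothing about the size of $v$ on the left.

\section{Proof of Theorem \ref{main}}\label{sproof}

\subsection{Three lemmas}

We say that $v(t)$ has a \emph{$\delta$-soliton at $(c,\xi)$} if, in the scale $c$ and with the origin moved to $\xi$,
\[
\|v(t)-Q_1\|_{L^2(-1/\delta,\infty)}+\int e^{-|y|/2}|v(t)-Q_1|\,dy\le\delta .
\]
Given constants $\mu$ and $D$, a \emph{barrier} is a triple $(t_0,X_0,s)$ with $s\ge1$ and
\[
m(v(t),X_0)\le\mu s^{3/2}\qquad\text{for }t_0\le t\le t_0+Ds^{-3/2}.
\]
It is \emph{broken} at a time $T>t_0$ if $m(v(T),X_0+s(T-t_0))\ge\theta s^{3/2}$.

\begin{lem}[formation]\label{form}
For every $\delta>0$ there are $\mu\in(0,\theta)$ and $D\ge2$ such that the following holds for small $\eps$. If a barrier $(t_0,X_0,s)$ of an $\eps$-solution is broken at time $T$, then some $v(t_*)$ has a $\delta$-soliton at $(c_*,\xi_*)$, where
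\[
c_*\ge s,\qquad t_0+Ds^{-3/2}\le t_*\le t_0+2(T-t_0),\qquad\xi_*\ge X_0-Cs^{-1/2}.
\]
Moreover, for every $\nu>0$ there is $K_\nu$, depending only on $\nu$, such that
\begin{equation}\label{junk}
m(v(t),\xi_*+K_\nu c_*^{-1/2})\le(\mu+\nu+C\eps)c_*^{3/2}\quad\text{for }t_*-Dc_*^{-3/2}\le t\le t_* .
\end{equation}
\end{lem}

The strength of a solitary wave is measured by
\begin{equation}\label{H}
H_c(w)=\int Q_cw-\frac12\int Q_c^2 .
\end{equation}
For KdV we have $H_c(Q_c^0)=\frac13c^{3/2}$.

\begin{lem}[repulsion]\label{rep}
There are absolute constants $\delta,\gamma\in(0,\frac1{10})$ such that the following holds for small $\eps$. Let $v$ be an $\eps$-solution, and let $v(0)$ have a $\delta$-soliton at $(1,0)$. Then there are $t_e\in(0,\infty]$ and $C^1$ functions $c,\xi$ that satisfy (\ref{track}) with $s=1$ up to time $t_e$. With
\[
\eta(y,t)=v(y+\xi,t)-Q_c(y),\qquad p=|\dot c|+|\dot\xi-c|,
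\]
they also satisfy
\begin{equation}\label{phase}
|\xi(0)|\le1,\qquad m(\eta,-1)\le\frac\theta{10},\qquad\int_0^{t_e}\Bigl(p^2+\int Q_c\eta^2dy\Bigr)dt\le C .
\end{equation}
(i) If $t_e<\infty$, then $H_c(v(\cdot+\xi))\ge\frac13(1+2\gamma)^{3/2}$ at time $t_e$.

\noindent(ii) If $t_e=\infty$, then $c(t)$ has a limit, and $p$, $\int Q_c\eta^2$ and $m(\eta,-R)$ tend to $0$ for every $R$.
\end{lem}

\begin{lem}\label{slow}
For all $s\in[1,2]$, $K$ and $\nu>0$ there is $L$ such that the following holds for small $\eps$. If $v$ is an $\eps$-solution with $m(v(t),K+st)\le\theta s^{3/2}$ for $-1\le t\le L$, then $H_c(v(0))\le\frac13s^{3/2}+\nu$ for all $c\in[\frac12,2]$.
\end{lem}

\subsection{The leading solitary wave}

We take $\delta,\gamma$ from Lemma \ref{rep} and then $\mu,D$ from Lemma \ref{form}.

\begin{lem}\label{cycle}
There is an absolute $\eps_0>0$ such that, if an $\eps_0$-solution $v$ has a broken barrier, then one of the following holds.

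\noindent(I) From some time on, and in some scale $c_*\ge1$, case (ii) of Lemma \ref{rep} occurs.

\noindent(II) Case \textbf{B} of Theorem \ref{main} holds for $v$.
\end{lem}

\begin{proof}
Put $\nu=\gamma\mu/3$. Lemma \ref{form} gives a $\delta$-soliton. We pass to the scale $c_*$, move $(\xi_*,t_*)$ to the origin and apply Lemma \ref{rep}. If $t_e=\infty$, we have (I). Suppose that $t_e<\infty$.

Choose $K_1\ge K_\nu+1$ so that $m(Q_c,K_1)\le\theta/10$. By (\ref{phase}), Lemma \ref{ahead} applies to the curve $X=\xi+K_1$. Together with (\ref{junk}) and the monotonicity of $\xi$, it gives an absolute constant $K_2$ such that, for small $\eps_0$,
\[
m(v(t),\xi(t_e)+K_2)\le\mu+3\nu\le\mu(1+\gamma)^{3/2},\qquad-D\le t\le t_e .
\]
So with $s=1+\gamma$ the triple $(t_e-Ds^{-3/2},\,\xi(t_e)+K_2,\,s)$ is a barrier. Apply Lemma \ref{slow} with the origin at $(\xi(t_e),t_e)$ and $K=K_2+Ds^{-1/2}$. In view of Lemma \ref{rep}(i), this barrier is broken by the time $t_e+L$, where $L$ is an absolute constant. This fixes $\eps_0$.

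Lemma \ref{form} now gives a new $\delta$-soliton, of speed at least $1+\gamma$, at a time in $[t_e,t_e+D+2L]$. If $K_2$ was taken large enough, the new function $\xi$ starts to the right of $\xi(t_e)$. We repeat the construction.

If it never ends, we obtain in the original variables intervals $[t_k,t_k']$ on which Lemma \ref{rep} holds in scales $c_k$, where
\[
c_{k+1}\ge(1+\gamma)c_k,\qquad0\le t_{k+1}-t_k'\le Cc_k^{-3/2}.
\]
We have $t_k\to\infty$, because the mass ahead of a fixed point is bounded on bounded time intervals. The gaps between the intervals have finite total length. The position $\xi$ does not decrease across a gap, and $\dot\xi\ge0.9c_k$ on $[t_k,t_k']$. Hence $\xi/t\to\infty$.

By (\ref{phase}), the integral of $c^{-5/2}\int Q_c\eta^2dx$ over $[t_k,t_k']$ is at most $Cc_k^{-3/2}$. This function is therefore integrable, and so it tends to $0$ outside a set of finite measure. This is (II).
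\end{proof}

\subsection{The supply of mass}

\begin{lem}\label{supply}
If $s<f(\ell)/\ell$, then $m(u(t),X_0+st)$ is unbounded in $t$ for every $X_0$.
\end{lem}

\begin{proof}
Suppose that it is bounded. Let $a=f'(\ell)$ and $s<s_1<s_2<f(\ell)/\ell<a$. For large $T$ and $0\le t\le T$ put
\[
\psi_1=\chi\Bigl(\frac{x-s_1T-a(t-T)}{(s_2-s_1)T}\Bigr),\qquad\psi=\psi_1\cdot\bigl(1-\chi(x/T-a)\bigr).
\]
The second factor varies only where $\psi_1=1$ and $x>X_0+st$. Hence
\[
\frac d{dt}\int\psi u=\int\partial_x\psi_1\,(f(u)-au)+\int\partial_x^3\psi_1\,(u-\ell)+O(T^{-1}).
\]
We have $f(u)-au\ge f(\ell)-a\ell+2(u-\ell)^2$ and $\chi'''^2\le C\chi'$. So the right side is at least $f(\ell)-a\ell-O(T^{-1})$.

At $t=0$ the function $\partial_x\psi_1$ is supported in $x\le-(a-s_2)T$. Thus (\ref{mean}) gives $\int\psi u_0\ge\ell(a-s_2)T-o(T)$, and therefore
\[
\int\psi u\Big|_{t=T}\ge(f(\ell)-\ell s_2)T-o(T).
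\]
But at time $T$ the weight is supported in an interval of length $O(T)$ ahead of $X_0+sT$. So the left side is $O(\sqrt T)$, a contradiction.
\end{proof}

\subsection{The whole train}

By scaling we may assume $f(\ell)/\ell=2$. In this subsection constants may depend on $N$ and on the speeds already found. Suppose that we have $N\ge0$ waves $Q_j=Q_{c_j(t)}(x-x_j(t))$ with $c_j\to V_j>0$ and $\dot x_j\to V_j$. Put
\[
S=\sum_{j\le N}Q_j,\qquad v=u-S,\qquad E=S_t+(S_{xx}+f(S))_x .
\]
The induction hypothesis is
\begin{gather}
e(t):=\int\bigl(Sv^2+E^2/S\bigr)dx\quad\text{is integrable at infinity and tends to }0,\label{ind1}\\
m(v(t),x_j(t)-R)\to0\quad\text{for all $j\le N$ and all $R$}.\label{ind2}
\end{gather}
For $N=0$ it is empty, and we put $e=0$.

\begin{lem}\label{peel}
For large $t_0$ the function $v$ is an $\eps_0$-solution on $[t_0,\infty)$. Under the conditions (\ref{track}), the wave $Q=Q_c(x-\xi)$ satisfies $\int_I\int SQ^2\le C$.
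\end{lem}

\begin{proof}
Equation (\ref{forced}) holds with $G_0=-E$ and $G_1=-P(S,v)$. By (\ref{pair}), $g^2\le Ce$, and (b) holds with $h=Ce$. Also
\[
\int_I\int Q(|G_0|+|G_1|)\le C\Bigl(\int_{t_0}^\infty e\,dt\Bigr)^{1/2}\Bigl(\int_I\int SQ^2\Bigr)^{1/2}.
\]
So it remains to bound $\int_I\int Q_jQ^2$ for each $j$.

If $V_j\le3s$, then $\sqrt{c_j}\le1.8\sqrt s$, while $2\sqrt c\ge1.89\sqrt s$. Since $|\partial_xQ_j|\le\sqrt{c_j}\,Q_j$, condition (\ref{track}) gives
\[
\int Q_jQ^2dx\le Cs^{3/2}Q_j\big|_{x=\xi}\le C\int Q_jv^2dx\le Ce(t).
\]
If $V_j>3s$, then $\dot x_j-\dot\xi\ge1$ and $\int Q_jQ^2dx\le Ce^{-|x_j-\xi|/2}$. In both cases the time integral is bounded.
\end{proof}

Take $t_0$ as in Lemma \ref{peel}. Then $(t_0,X_0,1)$ is a barrier for $v$ if $X_0$ is large. It is broken, by Lemma \ref{supply}, because $S$ has bounded mass. We apply Lemma \ref{cycle}. If $N=0$ and (II) holds, we are in case \textbf{B}. If $N\ge1$, then (II) contradicts (\ref{ind2}).

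Suppose therefore that (I) holds. It gives a new wave $Q=Q_{c_{N+1}}(x-x_{N+1})$, and we set $S'=S+Q$ and $v'=v-Q$. By (\ref{track}) and (\ref{ind2}), $x_j-x_{N+1}\to+\infty$ for $j\le N$. So $V_{N+1}\le V_N$ and $\int SQ^2\to0$. Hypothesis (\ref{ind2}) for $N+1$ follows from Lemma \ref{rep}(ii).

The new error is
\[
E'=E+\dot c_{N+1}\partial_cQ-(\dot x_{N+1}-c_{N+1})Q_x+\partial_xP(S,Q),\qquad|\partial_xP(S,Q)|\le CSQ .
\]
Hence
\[
\int\bigl(S'v'^2+E'^2/S'\bigr)\le C\Bigl(e+p^2+\int Qv'^2+\int SQ^2\Bigr).
\]
By Lemmas \ref{rep} and \ref{peel}, the right side is integrable and tends to $0$. This completes the induction.

Now (\ref{train}) follows from (\ref{ind2}). The mass of $u$ ahead of $x_N(t)$ is bounded, so $V_N\ge f(\ell)/\ell$ by Lemma \ref{supply}. At stage $N$ the function $v$ has mass bounded below near $x_{N+1}$. So $e(t)\ge C^{-1}e^{-\sqrt{c_N}(x_N-x_{N+1})}$, which gives (\ref{gaps}).

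Case \textbf{B} is incompatible with (\ref{train}) for $N=1$. It is also incompatible with an upper bound on $u$, since $\max Q_c\ge c/C$. Theorem \ref{main} is proved.\qed

\begin{proof}[Proof of Theorem \ref{weak}]
Multiplying $u$ by a constant, we may assume $f''(0)=6$. Choose $\delta_f$ so that $|f''-6|\le\eps_0$ on $[-\delta_f,\delta_f]$, and change $f$ outside this interval so that (\ref{fcond}) holds. The solution is not affected and is bounded, so case \textbf{A} occurs. By (\ref{train}) all the waves $Q_{V_n}$ have height at most $\delta_f$. They are therefore solitary waves of the original equation.
\end{proof}

\section{Formation of a solitary wave at the front}\label{sform}

\subsection{Passage to the KdV equation}

Let $\mathcal W(I)$ be the class of distributional solutions of $U_t+6UU_x+U_{xxx}=0$ on a time interval $I$ that lie in $L^2_{loc}(I;H^1_{loc})$ and are weakly continuous in $t$ with values in $L^2(a,\infty)$ for every $a$.

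Let $v_n$ be $\eps_n$-solutions with $\eps_n\to0$. Suppose that their mass ahead of a given line is bounded, uniformly on bounded time intervals. By Lemma \ref{behind}, the equation and the Aubin--Lions lemma, a subsequence converges to some $U\in\mathcal W$. The convergence is weak in $L^2(a,\infty)$ for all $a$ and $t$, and strong in $L^2_{loc}$ for almost all $t$. The following two facts are proved in Appendix 2.

\begin{lem}\label{spec}
Let $U\in\mathcal W([0,\infty))$ and $m(U(t),X_0+st)\le\theta s^{3/2}$ for all $t\ge0$. Then $\int U(0)w^2\le\int w'^2+\frac s4\int w^2$ for all $w\in C_0^\infty(\R)$.
\end{lem}

\begin{lem}\label{liou}
Let $U\in\mathcal W(\R)$. Suppose that for all $t$ and all $K\ge1$
\[
m(U(t),t+K)\le Ce^{-K/6},\qquad m(U(t),t-K)\le CK^{15}.
\]
Then $U=0$, or $U=Q^0(x-t-y_0)$ for some $y_0$.
\end{lem}

\subsection{Proof of Lemma \ref{slow}}

Suppose that the lemma fails along sequences $L\to\infty$, $\eps\to0$, with $c\to4\kappa^2$. The limit $U$ satisfies the hypothesis of Lemma \ref{spec}. By the polynomial bounds of Lemma \ref{behind}, we may take $w=\sech\kappa y$ in that lemma, and we may pass to the limit in $H_c$. Since $Q^0_{4\kappa^2}=2\kappa^2w^2$,
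\[
\lim H_c(v(0))\le2\kappa^2\Bigl(\frac{2\kappa}3+\frac s{2\kappa}\Bigr)-\frac83\kappa^3=s\kappa-\frac43\kappa^3\le\frac13s^{3/2}.
\]
This is a contradiction.\qed

\subsection{Proof of Lemma \ref{form}}

We may assume $s=1$ and $t_0=X_0=0$. Then $T>D$.

\textbf{Choice of the scale.} For $\lambda\ge1$ put
\[
s_\lambda(t)=\begin{cases}\lambda,&0\le t\le T,\\ \lambda(2-t/T)^{-2/3},&T\le t<2T,\end{cases}\qquad X_\lambda(t)=\int_0^ts_\lambda .
\]
The quantity $\max_tm(v(t),X_\lambda(t))\,s_\lambda(t)^{-3/2}$ is continuous in $\lambda$. It is at least $\theta$ for $\lambda=1$ and tends to $0$ as $\lambda\to\infty$. Fix $\lambda$ for which it equals $\theta$. Let $t_*$ be a point of maximum and put $c_*=s_\lambda(t_*)$. Since $\mu<\theta$, we have $t_*>D$.

Pass to the scale $c_*$ and move $(X_\lambda(t_*),t_*)$ to the origin. The curve becomes a convex curve $X(t)$, defined at least on $[-D,D)$. The function $s_\lambda^{-3/2}$ has Lipschitz constant at most $1/D$. Hence
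\begin{equation}\label{curve}
|\dot X^{-3/2}-1|\le\frac{|t|}D,\qquad m(v(t),X(t))\le\theta\dot X^{3/2},\qquad m(v(0),0)=\theta .
\end{equation}
Define $y_0$ by $m(Q^0,-y_0)=\theta$, and let $\xi_*$ be the point $x=y_0$.

\textbf{The mass ahead.} Let $0<\nu<1$ and $\nu_1=\frac12\nu^{2/3}$. Let $t_1$ be the first time at which $\dot X\ge\nu_1$. By (\ref{curve}), $t_1\le-D$. Either $t_1$ is the initial time of the curve, or $\dot X(t_1)=\nu_1$. In both cases $m(v(t_1),X(t_1))\le\mu+\nu/2$.

Apply Lemma \ref{ahead} in the scale $\dot X(t_1)$, with $\Lambda=2/\nu_1$. This is allowed, since that scale corresponds to a speed at least $1$ in the original variables. We obtain $K=K(\nu)$ such that
\begin{equation}\label{tight}
m(v(t),X(t)+K)\le\mu+\nu+C\eps,\qquad-D\le t\le D/2 .
\end{equation}
This proves (\ref{junk}).

\textbf{The limit.} It remains to show that $v(0)$ has a $\delta$-soliton at $(1,y_0)$. If the lemma were false, this would fail along a sequence $v_n$ with $\mu,\eps\to0$ and $D\to\infty$. By (\ref{curve}), $X_n(t)\to t$, and a subsequence converges to some $U\in\mathcal W(\R)$.

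Apply Lemma \ref{ahead} on $[t-\tau,t]$ with $\Lambda=2$. Let $n\to\infty$ and then $\tau\to\infty$, using (\ref{tight}). We get
\begin{equation}\label{expo}
\limsup_nm(v_n(t),t+K)\le Ce^{-K/6}.
\end{equation}
Together with Lemma \ref{behind}, this gives the hypotheses of Lemma \ref{liou}. So $U$ is zero or a soliton of speed $1$.

Let $J_n(t)=\int\chi(x+R)v_n^2$, and define $J$ in the same way for $U$. By (\ref{expo}), $J_n(t)\to J(t)$ for almost all $t$. By Lemma \ref{behind}, $J_n(0)\le J_n(-\tau)+C_R\tau$ for small $\tau>0$. Since $J$ is continuous, $\limsup J_n(0)\le J(0)$. Hence $v_n(0)\to U(0)$ strongly in $L^2(-R,\infty)$ for every $R$.

In particular $m(U(0),0)=\theta$, so $U(0)=Q^0(\cdot-y_0)$. The polynomial bound of Lemma \ref{behind} gives convergence in $L^1(e^{-|y|/2}dy)$ as well. Thus $v_n(0)$ has a $\delta$-soliton at $(1,y_0)$ for large $n$, a contradiction.\qed

\section{Repulsion}\label{srep}

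In this section we prove Lemma \ref{rep}. Fix $k_1,k_2\in C_0^\infty(-1,1)$ such that the matrix of their scalar products with $\partial_yQ^0$ and $\partial_cQ^0$ is invertible. Put $\omega(y)=\min(e^{0.55y},e^{0.1y})$. We need the following consequence of (\ref{PW}), which is proved in Appendix 1.

\begin{lem}\label{lin}
Let $w\in C([0,T];L^2)$ have compact support and satisfy $\int k_iw=0$ and
\[
w_t=\mathcal Aw+\alpha_1(t)\partial_yQ^0+\alpha_2(t)\partial_cQ^0+F_0+\partial_yF_1+\partial_y^2F_2,
\]
where $\alpha_i\in L^2_t$ and $e^{0.6|y|}F_i\in L^2_{t,y}$. Then, with $C$ independent of $T$,
\[
\|\omega w\|_{L^2_{t,y}}\le C\|\omega w(0)\|_{L^2}+C\sum_i\|\omega F_i\|_{L^2_{t,y}} .
\]
\end{lem}

The constants are chosen in the following order: $R$ large, $\rho$ small, $\gamma_1$ small, and finally $\delta$ and $\eps$ small. We write $e_0=\delta^2+\eps$ and $Q=Q_{c(t)}$.

\subsection{Modulation}

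The implicit function theorem gives $c,\xi$ such that $\int k_i\eta=0$. Initially
\[
|c(0)-1|+|\xi(0)|+\|\eta(0)\|_{L^2(-R-2,\infty)}\le C\delta .
\]
The central quantity is the accumulated force
\[
\Phi(T)=\int_0^T\int_{y<-1}Q\eta^2\,dy\,dt .
\]
We work on an interval $[0,T]$ on which
\begin{equation}\label{boot}
\Phi\le\gamma_1,\qquad|c-1|\le\rho,\qquad\|\eta\|_{L^2(-R-1,\infty)}\le\rho .
\end{equation}
In particular $0.95\le\sqrt c\le1.05$. Let $N=f(Q+\eta)-f(Q)-f'(Q)\eta$. By (\ref{fcond}), $2\eta^2\le N\le4\eta^2$. In the variable $y$,
\begin{equation}\label{eta}
\eta_t=\dot\xi\eta_y-(\eta_{yy}+f'(Q)\eta+N)_y+(\dot\xi-c)Q_y-\dot c\,\partial_cQ+G .
\end{equation}
Testing with $k_1$ and $k_2$ gives
\begin{equation}\label{mod}
p\le C\bigl(\|\eta\|_{L^2(-1,1)}+g\bigr).
\end{equation}
So (\ref{track}) holds with $s=1$, and condition (c) is available.

As a function of $x$, the remainder $\eta$ solves (\ref{forced}) with the forcing
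\[
\tilde G=G-\partial_xP(Q,\eta)+(\dot\xi-c)Q_y-\dot c\,\partial_cQ .
\]
Write $\int\psi\eta G=\int\psi vG-\int\psi QG$ and use (b), (c) and (\ref{pair}). For the weights of Lemma \ref{kato} we get
\begin{equation}\label{Gt}
\Bigl|\int\psi\eta\tilde G\Bigr|\le C\int(\psi+\psi_x)Q\eta^2+Cp\int\psi(1+|y|)Q|\eta|+r(t),
\end{equation}
where $\int_0^Tr\,dt\le C\eps$. We put
\[
Y=\int_0^T\int_{y>-1}e^{-y/2}\eta^2,\qquad\text{so that}\qquad\int_0^Tp^2\,dt\le C(Y+\eps).
\]

\subsection{The sign of the force}

Let $H(t)=H_c(v(\cdot+\xi))=M(c)+I$, where $M(c)=\frac12\int Q_c^2$ and $I=\int Q\eta$. Since $Q_{yyy}+f'(Q)Q_y=cQ_y$, equation (\ref{eta}) gives
\[
\dot H=\int Q_yN+(c-\dot\xi)\int Q_y\eta+\dot c\int\partial_cQ\,\eta+\int QG .
\]
On $y<-1$ we have $Q_yN\ge C^{-1}Q\eta^2$, however large $\eta$ is. The second and third terms are bounded by $Cp\,(\int Q\eta^2)^{1/2}$. The last one is controlled by (c). Therefore
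\begin{equation}\label{force}
H(T)-H(0)\ge C^{-1}\Phi-CY-C\eps,\qquad\int_0^T|\dot H|\,dt\le C(\Phi+Y+\eps).
\end{equation}

\subsection{The error near the wave is smaller than the force}

We claim that
\begin{equation}\label{key}
Y\le Ce^{-R/20}\Phi+C_Re_0 .
\end{equation}
Let $\zeta(y)=\chi(y+R+1)(1-\chi(y-R))$, and put
\[
W_-=\int_0^T\!\!\int_{-R-2}^{-R}\eta^2,\qquad W_0=\int_0^T\!\!\int\omega^2\zeta^2\eta^2,\qquad W_+=\int_0^T\!\!\int_R^\infty e^{-(y-R)/3}\eta^2 .
\]
Clearly
\begin{equation}\label{W-}
Y\le C(W_0+W_+),\qquad W_-\le Ce^{1.05R}\Phi .
\end{equation}

To bound $W_+$, apply Lemma \ref{kato}(ii) to $\eta$ with $X=\xi$, $Z=\xi+R$ and $s=1$. The weight vanishes for $y<0$. For $y>0$ it satisfies $(\psi+\psi_x)(1+y)Q\le Ce^{-R/3}e^{-y/2}$. So (\ref{Gt}) gives
\begin{equation}\label{W+}
W_+\le Ce^{-R/3}Y+Ce_0 .
\end{equation}

To bound $W_0$, put $w=\zeta\eta$. By (\ref{eta}),
\begin{align*}
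w_t=\mathcal Aw&+[\zeta,\mathcal A]\eta+\zeta\bigl((\dot\xi-c)Q_y-\dot c\,\partial_cQ\bigr)+\zeta G\\
&+\zeta\,\partial_y\bigl((\dot\xi-1)\eta-(f'(Q)-6Q^0)\eta-N\bigr).
\end{align*}
We apply Lemma \ref{lin} and list the contributions to $W_0$.
\begin{itemize}
\item The commutator has the form $F_0+\partial_yF_1+\partial_y^2F_2$, with $|F_i|\le C|\eta|$ and $F_i$ supported in $\operatorname{supp}\zeta'$. It contributes $Ce^{-1.1R}W_-+Ce^{R/5}W_+$.
\item The modulation term differs from $(\dot\xi-c)\partial_yQ^0-\dot c\,\partial_cQ^0$ by a function $F_0$ with $\|\omega F_0\|_{L^2}=o(1)p$. Here $o(1)\to0$ as $R\to\infty$ and $\rho,\eps\to0$. It contributes $o(1)(Y+\eps)$.
\item The initial value and $\zeta G$ contribute $C_Re_0$.
\item For the last line, note that $\|N\|_{L^1(-R-1,R+1)}\le4\rho\|\eta\|_{L^2(-R-1,R+1)}$. A compactly supported $L^1$ function is of the form $F_0+\partial_yF_1$ with compactly supported $F_i\in L^2$. So this line contributes $\sigma(W_-+W_0+W_+)$, where $\sigma\to0$ as $\rho,\eps\to0$ for fixed $R$.
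\end{itemize}
Take $\rho$ and $\eps$ so small that $\sigma\le e^{-1.1R}$. Then
\[
W_0\le Ce^{-1.1R}W_-+Ce^{R/5}W_++o(1)Y+C_Re_0 .
\]
Combining this with (\ref{W-}) and (\ref{W+}), we get
\[
Y\le Ce^{-R/20}\Phi+\bigl(Ce^{-2R/15}+o(1)\bigr)Y+C_Re_0 .
\]
This gives (\ref{key}) for large $R$. We fix $R$ so large that (\ref{force}) also yields
\begin{equation}\label{gain}
H(T)-H(0)\ge C^{-1}\Phi-C_Re_0 .
\end{equation}

\subsection{Closing the estimates}

Put $\gamma_2=\gamma_1+e_0$. By (\ref{key}), $\int_0^T(p^2+\int Q\eta^2)\,dt\le C_R\gamma_2$. Apply Lemma \ref{kato}(i) to $\eta$ with $X=\xi-R-2$, and use (\ref{Gt}). This gives
\[
m(\eta(t),-R-1)\le C_R\gamma_2 .
\]

Next, $|H(0)-M(1)|\le C\delta$, so $|H(t)-M(1)|\le C_R\gamma_2^{1/2}$ by (\ref{force}). We also have $\int_0^T(I^2+\dot c^2)\,dt\le C_R\gamma_2$. Hence every time interval of length one contains a point at which $|I|\le C_R\gamma_2^{1/2}$. On intervals of length at most one, $c$ varies by at most $C_R\gamma_2^{1/2}$. Since $M'\ge\frac14$ near $c=1$, it follows that $|c(t)-1|\le C_R\gamma_2^{1/2}$ on $[0,T]$.

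For small $\gamma_2$, the last two inequalities in (\ref{boot}) are thus strict. So the decomposition continues up to the first time $t_e$ at which $\Phi=\gamma_1$, and (\ref{phase}) holds.

If $t_e<\infty$, then (\ref{gain}) gives $H(t_e)\ge M(1)+\gamma_1/(2C)$ for small $\delta$ and $\eps$. Since $M(1)\to\frac13$ as $\eps\to0$, this proves (i) for some $\gamma>0$.

Let $t_e=\infty$. Apply Lemma \ref{ahead} to the curve $\xi+K_1$, where $K_1$ is large and fixed. Letting $t_2\to\infty$ and then $t_1\to\infty$, we get
\[
\limsup_{t\to\infty}m(v(t),\xi(t)+K_1+K)\le Ce^{-K/6}.
\]
By (\ref{phase}), $\int Q\eta^2\to0$ along a sequence of times. Along this sequence, therefore, $m(\eta,-R')\to0$ for every $R'$.

Now use Lemma \ref{kato}(i) with $X=\xi-R'-1$. By (\ref{Gt}) and (\ref{phase}), $\dot J$ is at most $1+J$ times an integrable function. Hence $m(\eta(t),-R')\to0$ as $t\to\infty$. Lemma \ref{behind} bounds $m(\eta,-R')$ by a polynomial in $R'$, so $\int Q\eta^2\to0$ and $I\to0$. By (\ref{force}), $H$ has a limit, and so does $c$. Finally $p\to0$ by (\ref{mod}). Lemma \ref{rep} is proved.\qed

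\section{Appendix 1}

\begin{proof}[Proof of Lemma \ref{kato}]
Kato's identity, justified by mollification, reads
\[
\frac d{dt}\int\psi v^2=\int(\psi_t+\psi_{xxx})v^2-3\int\psi_xv_x^2+2\int\psi_x(vf(v)-F(v))+2\int\psi vG .
\]
We have $|vf-F|\le3|v|^3$. Put $w=\sqrt{\psi_x}\,v$ and recall that $\|w\|_\infty^2\le2\|w\|_2\|w_x\|_2$.

(i) Here $\psi_t\le0$ and $\|w_x\|_2^2\le2\int\psi_xv_x^2+CA$. Since $\chi'\le C\chi^{2/3}$, H\"older's inequality gives
\[
\|w\|_2^2\le CJ^{2/3}A^{1/3},\qquad\int\sqrt{\psi_x}\,v^2\le CJ^{1/3}A^{2/3}.
\]
Therefore
\[
\int\psi_x|v|^3\le C\|w_x\|_2^{1/2}J^{1/2}A^{3/4}\le\tfrac1{12}\|w_x\|_2^2+CJ^{2/3}A,
\]
which proves (i).

(ii) Let $A_1=e^{-(Z-X)/3}A$. Then $\psi_t\le-\frac s2\psi_x$, and
\[
\int\psi_{xxx}v^2\le\tfrac19\|w\|_2^2+CA_1,\qquad\|w_x\|_2^2\le2\int\psi_xv_x^2+C\|w\|_2^2+CA_1 .
\]
Moreover,
\[
\int\psi_x|v|^3\le\theta^{1/2}s^{3/4}\|w\|_\infty\|w\|_2\le C\theta^{1/2}\bigl(\|w_x\|_2^2+s\|w\|_2^2\bigr).
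\]
Since $\frac s2-\frac19\ge\frac18$, this proves (ii) for small $\theta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{ahead}]
Use Lemma \ref{kato}(ii) with $s=\dot X$ and $Z(t)=\frac12(X(t)+X(t_2)+K)$. Then $Z-X\ge\frac K2+\frac14(t_2-t)$, so the error terms integrate to at most $C_\Lambda e^{-K/6}+C\int h$. At time $t_2$ the weight is at least $1-Ce^{-K/6}$ for $x\ge X(t_2)+K$. At time $t_1$ it is at most $Ce^{-K/6}$ for $x\le X(t_1)+\frac14(t_2-t_1)$. The mass ahead of $X$ is at most $\theta\Lambda^{3/2}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{behind}]
Constants may depend on $M$. Put
\[
\psi=(1+x/R)_+^6(1-\chi(x)),\qquad I=\int\psi v,\qquad B=\int_{-R}^0\psi'v^2 .
\]
We use $f(v)\ge\frac52v^2$, the bound $\int_{-R}^0\psi'''^2/\psi'\le C$, and condition (a). They give
\[
\dot I=\int\psi'''v+\int\psi'f(v)+\int\psi G\ge2B-C\sqrt R .
\]
By the Cauchy inequality $I^2\le CR^2B+C$. Hence
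\[
\dot I\ge B+\frac{I^2}{CR^2}-C\sqrt R,\qquad|t|\le1 .
\]
Suppose that $|I|$ exceeds a large multiple of $R^2$ at some time $|t|\le\frac34$. Then this Riccati inequality makes $I$ blow up within time $\frac14$, forward if $I>0$ and backward if $I<0$. So $|I|\le CR^2$ for $|t|\le\frac34$, and $\int_{-3/4}^{3/4}B\,dt\le CR^2$. Replacing $R$ by $4R$, we obtain
\[
\int_{-3/4}^{3/4}m(v(t),-2R)\,dt\le CR^3 .
\]

Now apply Lemma \ref{kato}(i) with a constant $X\in[-2R,R]$. We have $J\le CR^3$ at some time in $[-\frac34,-\frac12]$, and $\frac d{dt}(1+J)^{1/3}\le C(A+h)$. Hence $J\le CR^9$ for $|t|\le\frac12$. Returning to Lemma \ref{kato}(i), we get the bounds on $\dot J$ and, after summing over $O(R)$ values of $X$, on $v_x$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lin}]
Split $w(0)$ and the $F_i$ into their parts in $y<0$ and in $y>0$. Let $w^-$ and $w^+$ be the corresponding solutions with $\alpha_1=\alpha_2=0$. We estimate $w^-$ in $L^2_a$ with $a=0.55$, and $w^+$ with $a=0.1$. In each case the $L^2_a$ norms of the data coincide with their $\omega$-weighted norms.

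On $L^2_a$ the operator $\partial_y-\partial_y^3$ is a Fourier multiplier whose symbol has real part
\begin{equation}\label{symbol}
-a(1-a^2)-3ak^2 .
\end{equation}
So the inhomogeneous problem for this operator gains two derivatives in $L^2_t$, uniformly in $T$. Write $w^\pm=w_1+w_2+w_3$ as follows. The function $w_1$ solves that problem with the given forcing and zero initial value, so it is bounded in $L^2_tL^2_a$. The function $w_2$ solves it with the forcing $-6\partial_y(Q^0w_1)$, so it is bounded in $L^2_tH^1_a$. Then $w_3$ solves the equation for $\mathcal A$ with the given initial value and the forcing $-6\partial_y(Q^0w_2)\in L^2_tL^2_a$. By (\ref{PW}), $\Pi w_3$ is bounded in $L^2_tL^2_a$, and hence so is $\Pi w^\pm$.

All the data belong to both spaces, where the evolutions agree. So $w-\Pi w^--\Pi w^+$ lies in the generalized kernel of $\mathcal A$ for each $t$. Its two coordinates are bounded by means of the conditions $\int k_iw=0$. Since $\omega\le e^{ay}$ for both values of $a$, the lemma follows.
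\end{proof}

\section{Appendix 2}

\subsection{The Lax pair}\label{slax}

Let $U\in\mathcal W$ satisfy $m(U(t),X_0+t)\le\theta$, and let $\kappa\ge\frac12$. For small $\theta$ the map
\begin{equation}\label{ricc}
\beta\mapsto\int_x^\infty e^{2\kappa(x-z)}(U+\beta^2)\,dz
\end{equation}
is a contraction of the ball $\|\beta\|_{L^2}+\|\beta\|_{L^\infty}\le\frac18$ on the half-line $x\ge X_0+t$. Its fixed point satisfies $U=2\kappa\beta-\beta_x-\beta^2$. So the equation
\[
\Psi_{xx}=(\kappa^2-U)\Psi
\]
has a solution with $\Psi_x/\Psi=\beta-\kappa$. It is positive on this half-line and decays exponentially. We continue it to all $x$.

Fix $\zeta\in C_0^\infty(X_0+1,\infty)$ with $\zeta\ge0$ and $\int\zeta=1$, and normalize $\Psi$ by
\begin{equation}\label{norm}
\frac d{dt}\int\zeta(x-t)\ln\Psi\,dx=\int\zeta(x-t)\bigl[(1-4\kappa^2-2U)(\beta-\kappa)+U_x\bigr]dx .
\end{equation}
We claim that
\begin{equation}\label{lax}
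r:=\Psi_t+(4\kappa^2+2U)\Psi_x-U_x\Psi=0 .
\end{equation}

To see this, mollify $U$ in $x$ and construct $\Psi$ for the mollified function. That function solves KdV with a right side $\partial_xN$. As the mollification is removed, $N\to0$ in $L^1(a,\infty)$ for each $t$, boundedly on bounded time intervals. A direct computation gives $(-\partial_x^2-U+\kappa^2)r=\Psi\,\partial_xN$, whence
\[
\Psi r_x-\Psi_xr=-\Psi^2N-\int_x^\infty(\Psi^2)_xN .
\]
Condition (\ref{norm}) says that $\int\zeta(x-t)\,r/\Psi\,dx=0$. So $r\to0$ on the support of $\zeta(\cdot-t)$. By the differential equation for $r$, the same holds on every bounded interval. This proves (\ref{lax}).

In particular $\Psi_t\in L^2_{loc}$. Since $\Psi\in L^\infty_{loc}H^2_{loc}$, both $\Psi$ and $\Psi_x$ are continuous in $(x,t)$.

\subsection{Proof of Lemma \ref{spec}}

We may take $s=1$. If the inequality fails, then by Sturm's theorem $\Psi(\cdot,0)$ has a zero for some $\kappa>\frac12$. Choose $\zeta$ with $\|\zeta\|_{H^1}$ so small that the right side of (\ref{norm}) is at least $\frac12\kappa(4\kappa^2-1)$. By Jensen's inequality,
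\begin{equation}\label{grow}
m(\Psi(t),X_0+t)\to\infty,\qquad t\to\infty .
\end{equation}

On the other hand, (\ref{lax}) gives a conservation law in which $U$ does not appear:
\[
(\Psi^2)_t+\partial_xj=0,\qquad j=6\kappa^2\Psi^2+(\Psi^2)_{xx}-6\Psi_x^2 .
\]
At a zero of $\Psi$ we have $j=-4\Psi_x^2\le0$. Zeros are simple and lie behind the line $x=X_0+t$. So the largest zero $z(t)$ is continuous for as long as it does not escape to $-\infty$.

For large $M$ put $q=x+M-6\kappa^2t$. Let $\tilde\Psi$ equal $\Psi$ for $x>z(t)$ and $0$ for $x<z(t)$, up to the first time when $z(t)$ meets the line $q=0$. After that time let $\tilde\Psi=\Psi$. Near the curve $x=z(t)$ the function $\tilde\Psi$ is the positive part of $\Psi$, so the chain rule applies. We obtain
\[
\frac d{dt}\int q_+^6\tilde\Psi^2\le120\int q_+^3\tilde\Psi^2-36\int q_+^5\tilde\Psi_x^2\le0,
\]
by Hardy's inequality $\int q_+^3\tilde\Psi^2\le\frac14\int q_+^5\tilde\Psi_x^2$. Divide by $M^6$ and let $M\to\infty$. This gives $m(\Psi(t),X_0+t)\le m(\Psi(0),z(0))$ for all $t$, which contradicts (\ref{grow}).\qed

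\subsection{Proof of Lemma \ref{liou}}

Put $y=x-t$.

\textbf{Decay.} By hypothesis, $U$ is bounded in $L^2_a(dy)$ for $0<a\le\frac1{16}$, uniformly in $t\in\R$. By (\ref{symbol}), for $0<a<1$ the semigroup $e^{t(\partial_y-\partial_y^3)}$ decays exponentially in $L^2_a$. Its product with $\partial_y$ maps $e^{-ay}L^1$ to $L^2_a$ with norm at most $C_at^{-3/4}e^{-t/C_a}$. Hence
\[
U(t)=-3\int_{-\infty}^te^{(t-\tau)(\partial_y-\partial_y^3)}\partial_y(U^2)(\tau)\,d\tau .
\]
This formula turns a bound in $L^2_a$ into a bound in $L^2_{2a}$ whenever $2a<1$. After three steps we get $\sup_t\int e^yU^2<\infty$.

Let $\mathcal C$ be the class of $U\in\mathcal W(\R)$ for which this bound holds and $\sup_tm(U(t),t-K)$ grows at most polynomially in $K$.

\textbf{The Miura map.} Let $U\in\mathcal C$ and $\kappa=\frac12$. By Lemma \ref{spec}, the form $\int w'^2+(\frac14-U)w^2$ is nonnegative at every time. Then $\Psi$ has no zeros. Otherwise its restriction to the right of a zero, extended by $0$, would minimize this form and so solve the equation for $\Psi$ on the whole line, which is impossible.

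Thus $\beta=\Psi_x/\Psi+\frac12$ is defined everywhere, and $U=\beta-\beta_y-\beta^2$. By (\ref{lax}),
\begin{equation}\label{gardner}
\beta_t+(\beta_{xx}+3\beta^2-2\beta^3)_x=0
\end{equation}
in the original variables.

On the right, (\ref{ricc}) shows that $e^{y/2}\beta$ is bounded in $H^1$. On the left we use the equation $b_y+b^2=\frac14-U$ for $b=\beta-\frac12$. For test functions $w$ it gives
\[
\int w^2b^2\le4\int w'^2+2\int w^2\bigl|\tfrac14-U\bigr| .
\]
So the local $L^2$ norms of $\beta$ grow at most polynomially. By the same equation, so do its local $L^\infty$ and $H^1$ norms. Also $\beta\in L^2_{loc}(\R;H^2_{loc})$. The second Miura transform
\[
\tilde U=\beta+\beta_y-\beta^2
\]
of the solution of (\ref{gardner}) therefore solves KdV and belongs to $\mathcal C$.

\textbf{Monotonicity.} Let $B(t)=\int e^y\beta^2$. Integration by parts gives
\begin{align*}
\int e^yU^2&=\int e^y\bigl(\beta_y^2+2\beta^2-\tfrac83\beta^3+\beta^4\bigr)\ge\tfrac29B,\\
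\int e^y\tilde U^2&=\int e^y\bigl(\beta_y^2-\tfrac43\beta^3+\beta^4\bigr).
\end{align*}
Kato's identity for (\ref{gardner}), with the weight $e^{x-t}$, then becomes
\[
\dot B=-3\int e^y\tilde U^2 .
\]
So $B$ is bounded and non-increasing, and $\int_\R\int e^y\tilde U^2\,dy\,dt<\infty$.

Apply the same construction to $\tilde U\in\mathcal C$. The corresponding function $\tilde B$ is nonnegative and non-increasing. It is integrable on $\R$, since $\tilde B\le\frac92\int e^y\tilde U^2$. Hence $\tilde B=0$, and so $\tilde U=0$.

Thus $\beta_y=\beta^2-\beta$. The global solutions of this equation that vanish at $+\infty$ are $0$ and $(1+e^{y-y_0})^{-1}$. Since $B$ is constant, $y_0$ does not depend on $t$. Finally $U=-2\beta_y$, which is $0$ or $Q^0(y-y_0)$.\qed

\end{document}
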